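\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathop{\mathbb{E}}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bPi}{\boldsymbol{\Pi}}
\newcommand{\bG}{\boldsymbol{\Gamma}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\ty}{\tilde{y}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\thh}{\tilde{h}}

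\title{The Johnson-Lindenstrauss Lemma for Projective Clustering:\\ Tight Bounds for All Partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dimension to which a Gaussian Johnson-Lindenstrauss transform can map a dataset while preserving the cost of all of its projective clusterings. Consider clustering with $k$ affine subspaces of dimension $j$ under the $\ell_z$ cost, and put $r=j+1$. We prove that
\[ t=O\left(\frac{r\min\{r,k\}+r\log k+z}{\eps^2}\right) \]
dimensions preserve the cost of every partition up to a factor $1+\eps$. This bound is optimal up to an absolute constant for all $k\ge2$, $j\ge0$, $z\ge1$ and small $\eps$. In particular, it improves each bound of Charikar and Waingarten~\cite{CW25}:
\begin{itemize}
\item For $(k,z)$-subspace and $(k,z)$-flat approximation, $t=O((k+z)/\eps^2)$ replaces $\tilde O(zk^2/\eps^3)$.
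\item For $(k,z)$-line approximation, $t=O((\log k+z)/\eps^2)$ replaces $O((k\log\log n+z+\log(1/\eps))/\eps^3)$. The guarantee covers all partitions, which answers their open question.
\item For $(k,z)$-clustering, $t=O((\log k+z)/\eps^2)$ suffices. For $k$-means and $k$-median this removes the $\log(1/\eps)$ from the bound of Makarychev, Makarychev and Razenshteyn~\cite{MMR19}.
\end{itemize}
For fixed $z$, these three bounds are tight even when only the optimal cost has to be preserved.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Let $\calJ_{d,t}$ be the distribution of a $t\times d$ matrix with independent $\mathcal N(0,1/t)$ entries. By the Johnson-Lindenstrauss lemma~\cite{JL84}, a draw $\bPi\sim\calJ_{d,t}$ with $t=O(\log n/\eps^2)$ is likely to preserve all distances among $n$ given points up to a factor $1+\eps$. A clustering objective sums many distances, so it can survive a projection that distorts some of them badly. For $k$-means and $k$-median, a target dimension independent of $n$ is enough~\cite{BZD10,CEMMP15,MMR19}.

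Charikar and Waingarten~\cite{CW25} carried this phenomenon over to problems in which the data is fitted by a subspace, by a flat, or by $k$ lines. Their bounds are cubic in $1/\eps$ and concern only the optimal cost. For lines the bound still grows with $n$, and several flats of dimension two or more are not covered. This leaves the following question.
\begin{quote}
\textbf{Main Question}: What is the least $t$ for which $\bPi\sim\calJ_{d,t}$ preserves, with probability $0.9$, the cost of every clustering of a dataset by $k$ flats of dimension $j$?
\end{quote}

\subsection{Our Contribution}

Fix a real $z\ge1$ and a dataset $X=(x_1,\dots,x_n)$ in $\R^d$. A $j$-\emph{flat} is an affine subspace of dimension at most $j$. In $(k,j)$-\emph{projective clustering}, a partition $\calP=(P_1,\dots,P_k)$ of $[n]$, with empty parts allowed, has cost
\[ \cost_z(X,\calP)=\min_{j\text{-flats }L_1,\dots,L_k}\Big(\sum_{c=1}^k\sum_{a\in P_c}\dist(x_a,L_c)^z\Big)^{1/z}. \]
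The \emph{optimal cost} is the minimum over $\calP$. Four special cases have their own names: $(k,z)$-clustering uses $k$ points, $(k,z)$-line approximation uses $k$ lines, $(k,z)$-flat approximation uses one flat of dimension $k$, and $(k,z)$-subspace approximation uses one linear subspace of dimension $k$.

\begin{theorem}[Main Result]\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $k\ge1$, $j\ge0$, $r=j+1$, $z\ge1$ and $\eps,\delta\in(0,1)$, and let
\begin{equation}\label{eq:t}
t\ \ge\ C\cdot\frac{r\min\{r,k\}+r\log k+z+\log(1/\delta)}{\eps^2}.
\end{equation}
For every dataset $X$ in $\R^d$, with probability at least $1-\delta$ over $\bPi\sim\calJ_{d,t}$, all partitions $\calP$ into $k$ parts satisfy
\begin{equation}\label{eq:forall}
\frac{1}{1+\eps}\cdot\cost_z(X,\calP)\le\cost_z(\bPi X,\calP)\le(1+\eps)\cdot\cost_z(X,\calP).
\end{equation}
The same holds with linear subspaces in place of flats.
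\end{theorem}

In particular the optimal cost is preserved, and an $\alpha$-approximate partition of $\bPi X$ is a $(1+\eps)^2\alpha$-approximate partition of $X$. Figure~\ref{fig} lists the special cases.

\begin{figure}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c||c|c|}
\hline
Problem & Theorem~\ref{thm:main} & Prior best for general $z$\\ \hline
$(k,z)$-subspace & $O((k+z)/\eps^2)$ & $\tilde O(zk^2/\eps^3)$ \cite{CW25}\\
$(k,z)$-flat & $O((k+z)/\eps^2)$ & $\tilde O(zk^2/\eps^3)$ \cite{CW25}\\
$(k,z)$-line & $O((\log k+z)/\eps^2)$ & $O((k\log\log n+z+\log\frac1\eps)/\eps^3)$ \cite{CW25}\\
$(k,z)$-clustering & $O((\log k+z)/\eps^2)$ & $O((\log k+z\log\frac1\eps)/\eps^2)$ \cite{CW25}\\
$(k,j)$-projective, $j\ge2$ & $O((j\min\{j,k\}+j\log k+z)/\eps^2)$ & $\tilde O(zj^2\log n/\eps^3)$ \cite{KR15}\\ \hline
\end{tabular}
\caption{Target dimensions for constant failure probability. The bounds of \cite{CW25} are for the optimal cost only. See Section~\ref{sec:related} for \cite{MMR19} and for the case $z=2$.}\label{fig}
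\end{figure}

\textbf{Every Term Is Necessary.} For $k\ge2$, Theorem~\ref{thm:main} answers the main question up to an absolute constant.

\begin{theorem}[Lower Bound for All Partitions]\label{thm:lb}
There are absolute constants $c,\eps_0>0$ such that the following holds. Let $k\ge2$, $j\ge0$, $r=j+1$, $z\ge1$ and $0<\eps\le\eps_0$. Suppose that for every dataset, with probability at least $0.9$, \eqref{eq:forall} holds for all partitions. Then
\[ t\ge c\,(r\min\{r,k\}+r\log k+z)/\eps^2 . \]
\end{theorem}

\textbf{Preserving Only the Optimum.} One could hope to save dimensions by asking only for the optimal cost. In the four named problems, with $z$ fixed, no saving is possible.

\begin{theorem}[Lower Bound for the Optimal Cost]\label{thm:lb-opt}
There are absolute constants $c,\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$. Suppose that for every dataset, with probability at least $0.9$, the optimal cost is preserved up to a factor $1+\eps$. Then $t\ge c(k/\eps^2+z/\eps)$ for $(k,z)$-subspace and $(k,z)$-flat approximation, and $t\ge c(\log(2k)/\eps^2+z/\eps)$ for $(k,z)$-line approximation and $(k,z)$-clustering.
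\end{theorem}

These bounds match Theorem~\ref{thm:main} when $z=O(k)$ and $z=O(\log 2k)$ respectively, and also when $\eps$ is constant. For the optimal cost alone we leave two questions open. The dependence on large $z$ lies between $z/\eps$ and $z/\eps^2$, and we do not determine the right bound when $j$ and $k$ both grow.

\subsection{Related Work}\label{sec:related}

\paragraph{Dimension Reduction.} The study of random projections for $k$-means began with Boutsidis, Zouzias and Drineas~\cite{BZD10}. Cohen, Elder, Musco, Musco and Persu~\cite{CEMMP15} showed that $O(k/\eps^2)$ dimensions preserve the Frobenius cost of every rank-$k$ projection. For $z=2$ their theorem implies \eqref{eq:forall} with $t=O(kr/\eps^2)$, so the case $z=2$, $k=O(r)$ of Theorem~\ref{thm:main} is theirs. Our Theorem~\ref{thm:patterns} is an $\ell_z$ version of their guarantee, and like them we split the data into a structured part and a remainder.

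For $k$-means, Becchetti et al.~\cite{BBCGS19} obtained a dependence on $\log k+\log\log n$. Makarychev, Makarychev and Razenshteyn~\cite{MMR19} proved \eqref{eq:forall} for $j=0$ with $t=O((\log k+z\log(1/\eps)+z^2)/\eps^2)$, in our normalization of the cost. The need for $\log k$ when $j=0$ was known~\cite{MMR19,NSIZ21}. Kerber and Raghvendra~\cite{KR15} treated all $j$ and $k$ with a factor $\log n$. For some related objectives, such as clustering with discrete centers~\cite{JKSSY26} and min-sum clustering~\cite{DK26}, a dependence on $n$ is unavoidable.

\paragraph{Coresets.} The proofs in \cite{CW25} pass to a coreset and then use a theorem of Shyamalkumar and Varadarajan~\cite{SV12}, which finds a near-optimal $k$-dimensional subspace in the span of $\tilde O(k^2/\eps)$ points. Coresets for subspace approximation have since improved~\cite{WY24,LMW26}, but the coreset size enters that argument only through its logarithm. We also sample points in the analysis, but our samples are not coresets. This lets us treat $j\ge2$, where small coresets need not exist.

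\subsection{Organization}

Section~\ref{sec:overview} outlines the proof. Section~\ref{sec:prelim} reduces Theorem~\ref{thm:main} to a statement about regression. Section~\ref{sec:events} defines the two events that $\bPi$ must satisfy, and Section~\ref{sec:ls} analyzes weighted least squares under the first of them. Sections~\ref{sec:small} and~\ref{sec:large} finish the proof for $z<2$ and $z\ge2$. The lower bounds are proved in Appendix~\ref{sec:lb}.

\section{Overview of Techniques}\label{sec:overview}

We first fix the partition and the coordinates of each point within its flat. What remains is a regression problem, and its $\ell_z$ cost is a minimum (for $z<2$) or a maximum (for $z\ge2$) of weighted least-squares costs. This is the principle behind iteratively reweighted least squares. Least squares commutes with linear maps: if $e_a$ are the residuals of $X$, then $\Pi e_a$ are the residuals of $\Pi X$. So we must bound $\sum_a\langle e_a,Me_a\rangle$, where $M=\Pi^\top\Pi-I$, uniformly over partitions, coordinates and weights.

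\paragraph{Unbiased estimators.} Approximating a residual to high accuracy takes a number of data points that grows with $1/\eps$. Embedding the span of these points then costs a further factor $1/\eps^2$. We use instead a crude but unbiased estimator $\mathbf e$ of the residual $e$, built from $O(r)$ points. For two independent copies,
\[ \langle e,Me\rangle=\Ex\langle\mathbf e,M\mathbf e'\rangle \]
holds exactly. It is therefore enough that $M$ is small on the span of a typical sample, and the variance of the estimator only affects the constant.

\paragraph{One event for all sampling distributions.} The sampling distribution depends on the partition, and hence on $\Pi$. Write $x_a=h_a+y_a$, where $h_a$ lies on one of the $k$ subspaces of a fixed optimal solution. A union bound controls all sums of $O(r)$ of these subspaces, which explains the terms $r\min\{r,k\}$ and $r\log k$. When a point is sampled, we keep $y_a$ only with some probability and rescale it to remain unbiased. As a result, every distribution we use has bounded density with respect to a single measure that does not depend on $\Pi$. One exponential moment under that measure controls them all, as in PAC-Bayesian arguments.

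\paragraph{From least squares to $\ell_z$.} For $z<2$ the weights are unbounded, and capping them at one level would cost a factor $\log(1/\eps)$. We raise the cap continuously and show that the derivative of the error is integrable. For $z>2$ the weights may concentrate on rare points, and sampling would give the product $rz$ instead of the sum $r+z$. A single low-rank term causes this, and we bound it by a Gaussian comparison.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the Frobenius and nuclear norms, and $p^*$ for the conjugate exponent of $p$. Logarithms are natural. The symbols $\lesssim$ and $O(\cdot)$ hide absolute constants.

We use the following facts. The first is \cite[Theorem II.13]{DS01}, and the other two can be found in \cite{BLM13}.
\begin{itemize}
\item[(G1)] Let $A$ be a subspace of dimension $m$, and let $u\ge0$. With probability at least $1-2e^{-u^2/2}$, all unit vectors $x\in A$ satisfy $\big|\|\bPi x\|-1\big|\le(\sqrt m+u)/\sqrt t$.
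\item[(G2)] If $\bg\sim\mathcal N(0,I_m)$ and $\Phi$ is $1$-Lipschitz, then $\mathrm{Var}\,\Phi(\bg)\le1$ and $\Pr[\Phi(\bg)>\Ex\Phi(\bg)+u]\le e^{-u^2/2}$. In particular, $(\Ex\|\bg\|^p)^{1/p}\lesssim\sqrt{m+p}$ for $p\ge1$.
\item[(G3)] (Sudakov--Fernique.) If centered Gaussian processes satisfy $\Ex(\mathbf X_s-\mathbf X_{s'})^2\le\Ex(\mathbf Y_s-\mathbf Y_{s'})^2$ for all $s,s'$, then $\Ex\sup_s\mathbf X_s\le\Ex\sup_s\mathbf Y_s$.
\end{itemize}

\begin{lemma}[Guruswami and Sinop {\cite[Theorem 1.1]{GS12}}]\label{lem:css}
For any finite family of vectors $h_a$ and any linear subspace $L^\star$ of dimension at most $r$, some subspace $L$ spanned by at most $2r$ of the $h_a$ satisfies $\sum_a\dist(h_a,L)^2\le2\sum_a\dist(h_a,L^\star)^2$.
\end{lemma}

\subsection{Patterns}

\begin{definition}[Patterns]
A $(k,r)$-pattern $\calU$ is a partition $(P_1,\dots,P_k)$ of $[n]$ together with vectors $u_1,\dots,u_n\in\R^r$. Its cost on a dataset $X$ in $\R^d$ is
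\[ \cost_z(X,\calU)=\min_{V_1,\dots,V_k\in\R^{d\times r}}\Big(\sum_{c=1}^k\sum_{a\in P_c}\|x_a-V_cu_a\|^z\Big)^{1/z}. \]
\end{definition}

\begin{theorem}[Johnson-Lindenstrauss for Patterns]\label{thm:patterns}
Let $t$ satisfy \eqref{eq:t}. For every dataset $X$, with probability at least $1-\delta$, the costs $\cost_z(\bPi X,\calU)$ and $\cost_z(X,\calU)$ are within a factor $1+\eps$ of each other for all $(k,r)$-patterns $\calU$.
\end{theorem}

This implies Theorem~\ref{thm:main}. Indeed, in any ambient dimension, $\cost_z(X,\calP)$ is the infimum of $\cost_z(X,\calU)$ over patterns with partition $\calP$ and all $u_a\in\{1\}\times\R^j$. For linear subspaces, take $u_a\in\{0\}\times\R^j$.

Until the end of Section~\ref{sec:large} we prove Theorem~\ref{thm:patterns}. Put
\[ D=r\min\{r,k\}+r\log k+z+\log(1/\delta),\qquad \gamma=\sqrt{D/t},\qquad \varphi(b)=\sqrt{b/t}+b/t. \]
By \eqref{eq:t} we may assume that $\gamma$ is less than a small absolute constant, and it suffices to prove distortion $1+O(\gamma)$. Padding with zero coordinates, we also assume $d\ge r$.

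\subsection{The Reference Solution}

Choose linear subspaces $F_1,\dots,F_k$ of dimension $r$ that minimize $(\sum_a\min_i\dist(x_a,F_i)^z)^{1/z}$, and let $\Delta$ be twice the minimum. Let $h_a$ be a nearest point to $x_a$ in $\bigcup_iF_i$, and put $y_a=x_a-h_a$ and $H=(h_1,\dots,h_n)$. Define a strictly positive probability vector by
\[ \mu_a=\frac1{2n}+\frac{\|y_a\|^z}{2\sum_b\|y_b\|^z}, \]
or by $\mu_a=1/n$ if $\Delta=0$. Then
\begin{equation}\label{eq:ref}
\|y_a\|\le\Delta\mu_a^{1/z}\ \text{ for all }a,\qquad \Delta\le2\,\cost_z(X,\calU)\ \text{ for all patterns }\calU.
\end{equation}
None of these objects depends on $\bPi$.

\subsection{Weighted Residuals}\label{sec:normal}

Given a pattern and weights $w\in\R^n_{\ge0}$, let
\[ f(X,w)=\min_{V_1,\dots,V_k}\sum_c\sum_{a\in P_c}w_a\|x_a-V_cu_a\|^2 . \]
We normalize each part $P$ as follows. For $a\in P$, let $\tx_a,\thh_a,\ty_a$ be $\sqrt{w_a}$ times $x_a,h_a,y_a$. Write the vectors $\sqrt{w_a}u_a$ in a basis of their span in which they become $\tu_a\in\R^{r'}$ with $\sum_{a\in P}\tu_a\tu_a^\top=I$. Here $0\le r'\le r$. Put
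\[ V^\star=\sum_{a\in P}\tx_a\tu_a^\top,\qquad e_a=\tx_a-V^\star\tu_a . \]
Then $\sum_{a\in P}e_a\tu_a^\top=0$, so every $V\in\R^{d\times r'}$ satisfies
\begin{equation}\label{eq:pyth}
\sum_{a\in P}\|\tx_a-V\tu_a\|^2=\sum_{a\in P}\|e_a\|^2+\|V-V^\star\|_F^2 .
\end{equation}
We call $e_1,\dots,e_n$ the \emph{weighted residuals} of $X$. For a linear map $\Pi$, the weighted residuals of $\Pi X$ are $\Pi e_a$. Hence, with $M=\Pi^\top\Pi-I$,
\begin{equation}\label{eq:err}
f(X,w)=\sum_a\|e_a\|^2,\qquad f(\Pi X,w)-f(X,w)=\sum_a\langle e_a,Me_a\rangle .
\end{equation}

\section{The Important Events}\label{sec:events}

We call the elements of $\{0,1,\dots,n\}$ \emph{labels}, and we set $y_0=0$ and $\mu_0=1$. For a tuple of labels $T=(a_1,\dots,a_s)$, put $\mu(T)=\prod_i\mu_{a_i}$. A \emph{$T$-space} is any subspace
\[ F_{i_1}+\dots+F_{i_s}+\mathrm{span}(y_{a_1},\dots,y_{a_s}),\qquad i_1,\dots,i_s\in[k]. \]
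Let $\xi(T)$ be the maximum of $|\langle x,Mx'\rangle|$ over vectors $x,x'$ of norm at most $1$ that lie in a common $T$-space. A random tuple $\bT$ of length $s$ is \emph{$\Lambda$-spread} if $\Pr[\bT=T]\le\Lambda^s\mu(T)$ for every $T$.

Next, let $\ell=z+\log k$ and $\hat y_a=y_a/(\Delta\mu_a^{1/z})$, with $\hat y_a=0$ if $\Delta=0$. By \eqref{eq:ref}, $\|\hat y_a\|\le1$. For matrices $A$ with $d$ columns, define
\[ N(A)=\Big(\sum_{a=1}^n\mu_a\|A\hat y_a\|^{2\ell}\Big)^{1/(2\ell)},\qquad
\calB=\big\{B\in\R^{d\times r}:\|AB\|_F\le N(A)\text{ for all }A\big\}. \]
Taking $A=I$ shows that $\|B\|_F\le1$ on $\calB$.

\begin{definition}[The Events]
Let $C_0$ be a large absolute constant. We consider two properties of a map $\Pi$.
\begin{itemize}
\item $\bE_1$: For all $s,\Lambda,p\ge1$ and every $\Lambda$-spread random tuple $\bT$ of length $s$,
\[ \Big(\Ex_{\bT}\xi(\bT)^p\Big)^{1/p}\le C_0\,\varphi\big(r\min\{s,k\}+s\log(2k\Lambda)+p+\log(1/\delta)\big). \]
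\item $\bE_2$: Every $B\in\calB$ satisfies $|\tr(B^\top MB)|\le C_0\gamma$.
\end{itemize}
\end{definition}

In $\bE_1$ the map is fixed, and the distribution of $\bT$ may depend on it.

\begin{lemma}\label{lem:e1}
Event $\bE_1$ holds with probability at least $1-\delta/2$.
\end{lemma}

\begin{proof}
Let $\kappa(T)$ be the maximum of $t(\|\bPi x\|-1)^2$ over unit vectors $x$ in $T$-spaces. Since $M$ is symmetric, $\xi(T)\le2\varphi(\kappa(T))$. A tuple of length $s$ has at most $k^s$ spaces, each of dimension at most $m_s=r\min\{s,k\}+s$. By (G1), the maximum over one of them is at most $2m_s+2\mathbf u^2$, where $\mathbf u\ge0$ and $\Pr[\mathbf u>u]\le2e^{-u^2/2}$. This tail bound gives $\Ex e^{\mathbf u^2/4}\le3$, so $\Ex_{\bPi}e^{\kappa(T)/8}\le3k^se^{m_s/4}$.

The weights $\mu(T)$ of the tuples of length $s$ sum to $2^s$. Apply Markov's inequality for each $s$ with failure probability $\delta2^{-s-1}$. With probability at least $1-\delta/2$,
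\[ \sum_{T\text{ of length }s}\mu(T)e^{\kappa(T)/8}\le\frac6\delta(4k)^se^{m_s/4}\qquad\text{for all }s\ge1. \]
Fix such a map, and let $\bT$ be $\Lambda$-spread. Then $\Ex_{\bT}e^{\kappa(\bT)/8}\le e^b$ for some $b\lesssim r\min\{s,k\}+s\log(2k\Lambda)+\log(1/\delta)$. Thus $\Pr[\kappa(\bT)>8(b+u)]\le e^{-u}$, and $(\Ex\kappa(\bT)^p)^{1/p}\lesssim b+p$. The claim follows from $\xi\le2\varphi(\kappa)$.
\end{proof}

For $\bE_2$ we need a rank-$r$ variant of Chevet's inequality~\cite{Che78}. It is proved by the usual comparison argument.

\begin{lemma}\label{lem:chevet}
Let $\mathcal Z$ be a compact set of $t\times d$ matrices of rank at most $r\le\min\{t,d\}$. Let $\bG,\bG_1,\bG_2$ be standard Gaussian matrices of sizes $t\times d$, $r\times t$ and $r\times d$. Then
\[ \Ex\sup_{Z\in\mathcal Z}\langle\bG,Z\rangle\le\sqrt5\Big(\Ex\sup_{Z\in\mathcal Z}\|\bG_1Z\|_*+\Ex\sup_{Z\in\mathcal Z}\|\bG_2Z^\top\|_*\Big). \]
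\end{lemma}

\begin{proof}
For each $Z$ fix a singular value decomposition $Z=USW^\top$, with $S$ of size $r\times r$. For two such matrices,
\[ Z-Z'=(US-U'S')W^\top+U'(S'-S)W^\top+U'(WS-W'S')^\top . \]
Comparing the norms of corresponding columns gives $\|S-S'\|_F\le\|US-U'S'\|_F$. Therefore
\[ \|Z-Z'\|_F^2\le\big(2\|US-U'S'\|_F+\|WS-W'S'\|_F\big)^2\le5\|US-U'S'\|_F^2+5\|WS-W'S'\|_F^2 . \]
So (G3) compares $\langle\bG,Z\rangle$ with $\sqrt5\,(\tr(\bG_1US)+\tr(\bG_2WS))$, where $\bG_1,\bG_2$ are independent. Finally, $\tr(\bG_1US)=\tr(\bG_1ZW)\le\|\bG_1Z\|_*$, and likewise $\tr(\bG_2WS)\le\|\bG_2Z^\top\|_*$.
\end{proof}

\begin{lemma}\label{lem:e2}
Event $\bE_2$ holds with probability at least $1-\delta/2$.
\end{lemma}

\begin{proof}
Let $\Psi(\Pi)=\sup_{B\in\calB}\big|\|\Pi B\|_F^2-\|B\|_F^2\big|$, and let $\bPi'$ be an independent copy of $\bPi$. The matrices $(\bPi\pm\bPi')/\sqrt2$ are again independent copies of $\bPi$. By Jensen's inequality,
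\[ \Ex\Psi\le\Ex\sup_B\big|\|\bPi B\|_F^2-\|\bPi'B\|_F^2\big|=2\Ex\sup_B|\langle\bPi B,\bPi'B\rangle|=\frac2{\sqrt t}\Ex\sup_B|\langle\bG,\bPi'BB^\top\rangle| . \]
Condition on $\bPi'$ and apply Lemma~\ref{lem:chevet} to the matrices $Z=\pm\bPi'BB^\top$. They satisfy
\[ \|\bG_1Z\|_*\le\|\bG_1\bPi'B\|_F\|B\|_F\le N(\bG_1\bPi'),\qquad\|\bG_2Z^\top\|_*\le N(\bG_2)N(\bPi') . \]
Use $\Ex N\le(\Ex N^{2\ell})^{1/(2\ell)}$, the moment bound in (G2), and $\ell\le t$. These give $\Ex N(\bPi')\lesssim1$, and both $\Ex N(\bG_2)$ and $\Ex N(\bG_1\bPi')$ are $O(\sqrt{r+\ell})$. Hence $\Ex\Psi\lesssim\sqrt{(r+\ell)/t}\lesssim\gamma$.

For the tail bound, let $\Phi(\Pi)=\sup_B\big|(1+\|\Pi B\|_F^2)^{1/2}-(1+\|B\|_F^2)^{1/2}\big|$. This function is $1$-Lipschitz in the Frobenius norm, and $\Phi\le\Psi\le\Phi\cdot(3+\Phi)$. By (G2), with probability at least $1-\delta/2$ we have $\Phi\le\Ex\Psi+\sqrt{2\log(2/\delta)/t}\lesssim\gamma$.
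\end{proof}

From now on we fix a map $\Pi$ that satisfies $\bE_1$ and $\bE_2$, and an arbitrary pattern $\calU$. All remaining randomness belongs to the analysis.

\section{Weighted Least Squares}\label{sec:ls}

\subsection{An Unbiased Estimator}

Consider one part $P$, normalized as in Section~\ref{sec:normal}. For $\sigma^2>0$, the \emph{$\sigma^2$-thinning} of $\tx_a$ is the following labeled random vector. With probability $q=\|\ty_a\|^2/(\|\ty_a\|^2+\sigma^2)$ it equals $\thh_a+\ty_a/q$ and has label $a$. Otherwise it equals $\thh_a$ and has label $0$. Its mean is $\tx_a$, and its expected squared distance from $\tx_a$ is at most $\sigma^2$. It has label $a$ with probability at most $\|\ty_a\|^2/\sigma^2$.

The next lemma combines thinning with leverage score sampling~\cite{DMM08}. It proceeds in rounds, as in~\cite{DRVW06}.

\begin{lemma}\label{lem:sample}
Let $m\ge1$ be an integer and $s=2r+52rm$. Suppose that $\tau\ge0$ satisfies
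\[ \sum_{a\in P}\|e_a\|^2\le\tau,\qquad\sum_{a\in P}\|\ty_a\|^2\le m\tau,\qquad\|\ty_a\|^2\le mk\tau\mu_a\ \text{ for all }a\in P. \]
Then there are a random matrix $\bV$ and an $mk$-spread tuple $\bT$ of length $s$ such that the columns of $\bV$ lie in a common $\bT$-space, and
\[ \Ex\bV=V^\star,\qquad\Ex\|\bV-V^\star\|_F^2\le\tau/m . \]
The lemma also holds for the dataset $H$, with $0$ in place of every $\ty_a$. In that case all labels are $0$.
\end{lemma}

\begin{proof}
We have $\sum_a\|\thh_a-V^\star\tu_a\|^2=\sum_a\|e_a-\ty_a\|^2\le4m\tau$. By Lemma~\ref{lem:css}, some subspace $L$ spanned by at most $2r$ of the $\thh_a$ has $\sum_a\dist(\thh_a,L)^2\le8m\tau$. Let $V_0$ be obtained by projecting the columns of $V^\star$ onto $L$. Then
\[ \|V_0-V^\star\|_F^2=\sum_a\dist(V^\star\tu_a,L)^2\le2\cdot4m\tau+2\cdot8m\tau=24m\tau . \]
If $\tau=0$ or $r'=0$, take $\bV=V_0$ and all labels $0$.

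Otherwise put $p_b=\|\tu_b\|^2/r'$, which is a probability distribution on $P$. Given a matrix $V$, draw $b$ from $p$, let $\mathbf x$ be the $\tau p_b$-thinning of $\tx_b$, and set $\mathbf Z=(\mathbf x-V\tu_b)\tu_b^\top/p_b$. Then $\Ex\mathbf Z=V^\star-V$. By \eqref{eq:pyth},
\[ \Ex\|\mathbf Z\|_F^2\le r'\sum_{b\in P}\big(\|\tx_b-V\tu_b\|^2+\tau p_b\big)\le r\big(2\tau+\|V-V^\star\|_F^2\big). \]
A \emph{round} adds to $V$ the average of $26rm$ independent copies of $\mathbf Z$. The result has mean $V^\star$ and mean squared error at most $(2\tau+\|V-V^\star\|_F^2)/(26m)$. Starting from $V_0$, the mean squared error is at most $\tau$ after one round and at most $3\tau/(26m)$ after two. Let $\bV$ be the result of two rounds.

Let $\bT$ consist of $2r$ zeros followed by the $52rm$ labels that were drawn. Each $\thh_a$ lies in some $F_i$, so one $\bT$-space contains $L$ and all sampled vectors, and hence the columns of $\bV$. The labels are independent. Each equals $b\ne0$ with probability at most $p_b\cdot\|\ty_b\|^2/(\tau p_b)\le mk\mu_b$. Since $\mu_0=1$, the tuple is $mk$-spread. The same proof applies to $H$, and then no nonzero label is ever drawn.
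\end{proof}

\subsection{The Distortion of the Residuals}

\begin{lemma}\label{lem:key}
Let $m\ge1$ be an integer, and suppose $w_a\|y_a\|^2\le m\Delta^2\mu_a$ for all $a\in[n]$. Then for every $\theta\in[0,1]^n$,
\[ \sum_a\theta_a|\langle e_a,Me_a\rangle|\lesssim\varphi\big(Dm\log(2m)\big)\cdot\Big(\sum_a\theta_a\|e_a\|^2+\frac{f(X,w)+\Delta^2}{m}\Big). \]
\end{lemma}

\begin{proof}
For a part $P$, put
\[ \tau=\sum_{a\in P}\|e_a\|^2+\Delta^2\Big(\frac1k+\sum_{a\in P}\mu_a\Big),\qquad\rho=\sum_{a\in P}\theta_a\|e_a\|^2+\frac\tau m . \]
The values of $\tau$ over the $k$ parts sum to $f(X,w)+2\Delta^2$. So it suffices to bound the contribution of $P$ by $O(\rho)\cdot\varphi(Dm\log(2m))$. We may assume $\tau>0$.

The hypotheses of Lemma~\ref{lem:sample} hold. Let $(\bV,\bT)$ and $(\bV',\bT')$ be independent copies of its output. Put
\[ \sigma_a^2=\Ex\|\tx_a-\bV\tu_a\|^2=\|e_a\|^2+\Ex\|(\bV-V^\star)\tu_a\|^2 , \]
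so that $\sum_{a\in P}\theta_a\sigma_a^2\le\rho$. Indices with $\sigma_a=0$ have $e_a=0$, and we ignore them.

Let $\mathbf x_a,\mathbf x_a'$ be fresh independent $\sigma_a^2$-thinnings of $\tx_a$. The vectors $\mathbf e_a=\mathbf x_a-\bV\tu_a$ and $\mathbf e_a'=\mathbf x_a'-\bV'\tu_a$ are independent, with mean $e_a$ and second moment at most $2\sigma_a^2$. Let $\bT_a$ be the concatenation of $\bT$, $\bT'$ and one more label, which is $a$ if either thinning has label $a$, and $0$ otherwise. Then $\mathbf e_a$ and $\mathbf e'_a$ lie in a common $\bT_a$-space. By Cauchy--Schwarz,
\begin{equation}\label{eq:onepoint}
|\langle e_a,Me_a\rangle|=|\Ex\langle\mathbf e_a,M\mathbf e_a'\rangle|\le\Ex\big[\xi(\bT_a)\|\mathbf e_a\|\|\mathbf e_a'\|\big]\le2\sigma_a^2\big(\Ex\xi(\bT_a)^2\big)^{1/2}.
\end{equation}

By a further independent choice, let $\bT^\star$ equal $\bT_a$ with probability $\theta_a\sigma_a^2/\rho$, and $(\bT,\bT',0)$ with the remaining probability. Its last label is independent of $(\bT,\bT')$, and it equals $a\neq0$ with probability at most
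\[ \frac{\theta_a\sigma_a^2}{\rho}\cdot\frac{2\|\ty_a\|^2}{\sigma_a^2}\le\frac{2mk\tau\mu_a}{\tau/m}=2m^2k\mu_a . \]
So $\bT^\star$ is $2m^2k$-spread and has length $O(rm)$. Event $\bE_1$ gives $(\Ex\xi(\bT^\star)^2)^{1/2}\lesssim\varphi(Dm\log(2m))$. Finally, \eqref{eq:onepoint} and Cauchy--Schwarz give $\sum_{a\in P}\theta_a|\langle e_a,Me_a\rangle|\le2\rho\,(\Ex\xi(\bT^\star)^2)^{1/2}$.
\end{proof}

\section{The Case $1\le z<2$}\label{sec:small}

Let $Z$ be either of the datasets $X$ and $\Pi X$, let $Z'$ be the other one, and put $K=\cost_z(Z,\calU)$. We will show that
\begin{equation}\label{eq:goal-small}
\cost_z(Z',\calU)^2\le K^2+O(\gamma)(K^2+\Delta^2).
\end{equation}
Since $\Delta\le2\,\cost_z(X,\calU)$, the choice $Z=X$ shows that the cost increases by at most a factor $1+O(\gamma)$. The choice $Z=\Pi X$ shows that it decreases by at most such a factor.

\subsection{A Path of Weights}

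Let $q=z/(2-z)\ge1$. Let $b_a$ be the distance paid by point $a$ in a solution attaining $\cost_z(Z,\calU)$. Define
\[ v_a=(b_a/K)^{2-z},\qquad\nu_a=\mu_a^{2/z-1},\qquad w_a(\lambda)=\frac1{v_a+\lambda\nu_a}\quad(\lambda>0), \]
with $v=0$ if $K=0$. Note that $\|v\|_q\le1$ and $\|\nu\|_q=1$. For $S\in\{X,\Pi X\}$ write $f_S(\lambda)=f(S,w(\lambda))$.

H\"older's inequality gives $\|\beta\|_z^2\le\|v+\lambda\nu\|_q\sum_aw_a(\lambda)\beta_a^2$ for all $\beta\in\R^n$. Also, $\sum_aw_a(\lambda)b_a^2\le K^{2-z}\sum_ab_a^z=K^2$. Therefore
\begin{equation}\label{eq:sandwich}
\cost_z(S,\calU)^2\le(1+\lambda)f_S(\lambda)\quad\text{for both datasets }S,\qquad f_Z(\lambda)\le K^2 .
\end{equation}

The function $f_S$ is nonincreasing. It is convex, because $(x,s)\mapsto\|x\|^2/s$ is jointly convex for $s>0$ and partial minimization preserves convexity. All weights are positive, so the least-squares fitted values are unique and smooth in $\lambda$. We may therefore differentiate $f_S$ with the minimizer held fixed. With $g_S=-f_S'$, this gives
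\begin{equation}\label{eq:deriv}
g_X(\lambda)=\frac1\lambda\sum_a\theta_a\|e_a\|^2,\qquad g_{\Pi X}(\lambda)=\frac1\lambda\sum_a\theta_a\|\Pi e_a\|^2,\qquad\theta_a=\lambda\nu_aw_a(\lambda)\in[0,1],
\end{equation}
where $e_a$ are the weighted residuals of $X$ for $w(\lambda)$. By \eqref{eq:sandwich}, $K^2/(1+\lambda)\le f_Z(\lambda)\le K^2$ for all $\lambda>0$. Convexity then gives
\begin{equation}\label{eq:slope}
g_Z(\lambda)\le\frac{K^2-f_Z(\lambda)}{\lambda}\le K^2 .
\end{equation}

\subsection{Integrating the Error}

By \eqref{eq:ref}, $w_a(\lambda)\|y_a\|^2\le\Delta^2\mu_a/\lambda$. So for $\lambda\in[\gamma,1]$, Lemma~\ref{lem:key} applies with $m=\lceil1/\lambda\rceil$. We have $m\log(2m)\lesssim\lambda^{-4/3}$ and $\gamma\lambda^{-2/3}\le\gamma^{1/3}$, so $\varphi(Dm\log(2m))\lesssim\gamma\lambda^{-2/3}$. By \eqref{eq:deriv} and $m\lambda\ge1$,
\[ |g_X(\lambda)-g_{\Pi X}(\lambda)|\lesssim\gamma\lambda^{-2/3}\big(g_X(\lambda)+f_X(\lambda)+\Delta^2\big). \]
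Whichever dataset $Z$ is, \eqref{eq:slope} implies $g_X\le K^2+|g_X-g_{\Pi X}|$. Since $\gamma^{1/3}$ is small, we may substitute this and rearrange:
\begin{equation}\label{eq:g}
|g_X(\lambda)-g_{\Pi X}(\lambda)|\lesssim\gamma\lambda^{-2/3}\big(K^2+f_X(\gamma)+\Delta^2\big).
\end{equation}
Lemma~\ref{lem:key} with $m=1$ and all $\theta_a=1$, together with \eqref{eq:err}, gives $|f_X(1)-f_{\Pi X}(1)|\lesssim\gamma(f_X(\gamma)+\Delta^2)$. Add to this the integral of \eqref{eq:g} over $[\gamma,1]$. Since $\int_0^1\lambda^{-2/3}d\lambda=3$, we obtain
\[ |f_X(\gamma)-f_{\Pi X}(\gamma)|\lesssim\gamma\big(K^2+f_X(\gamma)+\Delta^2\big). \]
By \eqref{eq:sandwich}, $f_X(\gamma)\le K^2+|f_X(\gamma)-f_{\Pi X}(\gamma)|$. Rearranging once more shows that the difference is $O(\gamma)(K^2+\Delta^2)$. Hence
\[ \cost_z(Z',\calU)^2\le(1+\gamma)f_{Z'}(\gamma)\le(1+\gamma)\big(K^2+O(\gamma)(K^2+\Delta^2)\big). \]
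This proves \eqref{eq:goal-small}, and with it Theorem~\ref{thm:patterns} for $z<2$. \qed

\section{The Case $z\ge2$}\label{sec:large}

Let $W=\{w\in\R^n_{\ge0}:\|w\|_{(z/2)^*}\le1\}$, so that $\|\beta\|_z^2=\max_{w\in W}\sum_aw_a\beta_a^2$. The weighted objective is linear in $w$ and convex in $(V_1,\dots,V_k)$, and $W$ is compact and convex. By the minimax theorem, $\cost_z(S,\calU)^2=\max_{w\in W}f(S,w)$ for every dataset $S$. In view of \eqref{eq:ref}, it suffices to show that each $w\in W$ satisfies
\begin{equation}\label{eq:goal-large}
|f(\Pi X,w)-f(X,w)|\lesssim\gamma\big(f(X,w)+\Delta^2\big).
\end{equation}

Fix $w\in W$. By \eqref{eq:ref} and H\"older's inequality, every $\psi\in\R^n_{\ge0}$ satisfies
\begin{equation}\label{eq:holder}
\sum_a\|\ty_a\|^2\psi_a\le\Delta^2\Big(\sum_{a=1}^n\mu_a\psi_a^{z/2}\Big)^{2/z}.
\end{equation}
In particular $\sum_a\|\ty_a\|^2\le\Delta^2$, and so $f(H,w)\le2f(X,w)+2\Delta^2$.

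Let $e^H_a$ be the weighted residuals of $H$, and put $B_c=\sum_{a\in P_c}\ty_a\tu_a^\top$. For $a\in P_c$ we have $e_a=e_a^H+\ty_a-B_c\tu_a$. Moreover $\sum_{a\in P_c}(e^H_a+\ty_a)\tu_a^\top=B_c$. Expanding \eqref{eq:err} therefore gives
\begin{equation}\label{eq:split}
f(\Pi X,w)-f(X,w)=\sum_a\big\langle e_a^H+\ty_a,\,M(e_a^H+\ty_a)\big\rangle-\sum_c\tr(B_c^\top MB_c).
\end{equation}

\subsection{The Pointwise Terms}

In each part $P$, apply Lemma~\ref{lem:sample} to $H$ with $m=1$ and $\tau=\sum_{a\in P}\|e_a^H\|^2$. The vector $\thh_a-\bV\tu_a$ has mean $e_a^H$, and its second moment $\sigma_a^2$ satisfies $\sum_{a=1}^n\sigma_a^2\le2f(H,w)$.

For each label $a$, let $T_a=(a,0,\dots,0)$ have length $108r+1$, and put $\xi_a=\xi(T_a)$. Two independent copies of $\thh_a-\bV\tu_a$ lie in a common $T_0$-space. Together with $\ty_a$, they lie in a common $T_a$-space. Taking expectations,
\[ \big|\big\langle e_a^H+\ty_a,\,M(e_a^H+\ty_a)\big\rangle\big|\le\xi_0\sigma_a^2+2\xi_a\sigma_a\|\ty_a\|+\xi_a\|\ty_a\|^2 . \]
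If $\mathbf a\in[n]$ is drawn from $\mu$, then $T_{\mathbf a}$ is $1$-spread. So $\bE_1$ with $p=z$ gives $(\sum_{a=1}^n\mu_a\xi_a^z)^{1/z}\lesssim\gamma$. As $\xi_0\le\xi_a$ for all $a$, also $\xi_0\lesssim\gamma$. By \eqref{eq:holder},
\[ \sum_a\xi_a^2\|\ty_a\|^2\lesssim\gamma^2\Delta^2,\qquad\sum_a\xi_a\|\ty_a\|^2\lesssim\gamma\Delta^2 . \]
Applying Cauchy--Schwarz to the middle terms, we find that the first sum in \eqref{eq:split} has absolute value $O(\gamma)(f(H,w)+\Delta^2)=O(\gamma)(f(X,w)+\Delta^2)$.

\subsection{The Low-Rank Terms}

Put $\omega_a=w_a\mu_a^{2/z-1}$ and $\alpha_c=(\sum_{a\in P_c}\mu_a\omega_a^{\ell^*})^{1/\ell^*}$. Since $\sum_{a\in P_c}\tu_a\tu_a^\top=I$, every matrix $A$ with $d$ columns satisfies
\[ \|AB_c\|_F^2\le\sum_{a\in P_c}\|A\ty_a\|^2=\Delta^2\sum_{a\in P_c}\mu_a\omega_a\|A\hat y_a\|^2\le\Delta^2\alpha_cN(A)^2 . \]
After padding with zero columns, $B_c$ thus belongs to $\Delta\sqrt{\alpha_c}\cdot\calB$. Event $\bE_2$ gives $|\tr(B_c^\top MB_c)|\lesssim\gamma\Delta^2\alpha_c$. Finally, $\ell\ge\log k$ and $\ell^*\le(z/2)^*$, so
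\[ \sum_c\alpha_c\le k^{1/\ell}\,\|\omega\|_{L^{\ell^*}(\mu)}\le3\,\|\omega\|_{L^{(z/2)^*}(\mu)}=3\,\|w\|_{(z/2)^*}\le3 . \]
The second sum in \eqref{eq:split} is therefore $O(\gamma\Delta^2)$ in absolute value. This proves \eqref{eq:goal-large}. Together with Lemmas~\ref{lem:e1} and~\ref{lem:e2}, it completes the proof of Theorems~\ref{thm:patterns} and~\ref{thm:main}. \qed

\appendix

\section{On the Optimality of the Target Dimension}\label{sec:lb}

The \emph{cost of a set} of points means its cost under the best single $j$-flat. Any $r=j+1$ points have cost $0$. For $r+1$ points there is a formula.

\begin{lemma}\label{lem:formula}
The cost of $p_0,\dots,p_r$ is the minimum of $\|\sum_i\alpha_ip_i\|/\|\alpha\|_{z^*}$ over nonzero $\alpha\in\R^{r+1}$ with $\sum_i\alpha_i=0$.
\end{lemma}

\begin{proof}
The points $p_i-\eta_i$ lie on a $j$-flat exactly when $\sum_i\alpha_i\eta_i=\sum_i\alpha_ip_i$ for some such $\alpha$. For fixed $\alpha$, H\"older's inequality and its equality case show that the least value of $(\sum_i\|\eta_i\|^z)^{1/z}$ under this constraint is the stated ratio.
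\end{proof}

\subsection{All Partitions: Proof of Theorem~\ref{thm:lb}}

We must have $t>j$, since otherwise all projected costs vanish.

\paragraph{The instances.} Let $f_1,\dots,f_r\in\R^j$ be the vertices of a simplex with centroid $0$. Let $v$ be a unit vector, and let $S_0,\dots,S_r$ be finite sets with $0\in S_i=-S_i$. We place $\R^j$, $v$ and the spans of the $S_i$ in mutually orthogonal subspaces. For a positive integer $\lambda$, the dataset is
\[ X_\lambda=(v+S_0)\cup\bigcup_{i=1}^r(\lambda f_i-rS_i). \]
For $s=(s_0,\dots,s_r)\in\prod_iS_i$, put $\bar s=\sum_is_i$. The partition $\calP(s)$ has first part
\[ Q(s)=\{v+s_0,\ \lambda f_1-rs_1,\ \dots,\ \lambda f_r-rs_r\}. \]
We use three choices of the sets $S_i$ and of the other parts. Sets that are not specified equal $\{0\}$. Let $\mathbf G=\max_s\langle\bg,\bar s\rangle$ for a standard Gaussian vector $\bg$.
\begin{enumerate}
\item[(a)] For $k\ge3$, let $m=\lfloor(k-1)/2\rfloor$. For $i\ge1$, let $S_i$ consist of $0$, of $m$ orthogonal vectors of length $1/\sqrt r$, and of their negatives. The $2mr$ points outside $Q(s)$ form $2m$ parts of $r$ points each. Here $(\Ex\mathbf G)^2\gtrsim r\log k$.
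\item[(b)] For $j\ge1$, let $m=\min\{r,k-1\}$. For $1\le i\le m$, let $S_i$ be a copy of $\{0\}\cup\{\pm1/\sqrt{jm}\}^j$. The points outside $Q(s)$ form $m$ parts, each on a $j$-flat. Here $(\Ex\mathbf G)^2\gtrsim jm\gtrsim r\min\{r,k\}$.
\item[(c)] Let $S_0$ consist of $0$, of $\lceil2^z\rceil$ orthogonal vectors of length $1/100$, and of their negatives. The points outside $Q(s)$ form one part. Here $(\Ex\mathbf G)^2\gtrsim z$.
\end{enumerate}
In each case $\|\bar s\|\le1$. We will show that $\Ex\mathbf G\lesssim\eps\sqrt t$. This proves the theorem, because $r\log k\le r\min\{r,k\}$ when $k=2$, and $r\min\{r,k\}\le z$ when $j=0$.

\paragraph{The limiting costs.} Almost surely $\bPi$ is injective on $\R^j$. For such a map $\Pi$, let $\Pi_\perp$ be $\Pi$ followed by the projection onto the orthogonal complement of $\Pi(\R^j)$. Let $\alpha^\star=(1,-1/r,\dots,-1/r)$ and $\beta=\|\alpha^\star\|_{z^*}\in[1,2]$. As $\lambda\to\infty$, the costs of $Q(s)$ and $\Pi Q(s)$ tend to
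\[ A(s)=\|v+\bar s\|/\beta\qquad\text{and}\qquad A'(s)=\|\Pi_\perp(v+\bar s)\|/\beta . \]
To see this, apply Lemma~\ref{lem:formula} with $\|\alpha\|_{z^*}=\beta$. A bounded ratio forces $\sum_{i\ge1}\alpha_if_i\to0$, so $\alpha$ approaches $\pm\alpha^\star$, which gives the lower bound on the limit. For the upper bound, a perturbation of $\alpha^\star$ of order $1/\lambda$ cancels the component in $\Pi(\R^j)$.

Let $R(s)$ and $R'(s)$ be the total cost of the other parts before and after applying $\Pi$. They vanish in (a) and (b). In (c) they do not depend on $\lambda$, and reflection through $v$ and through $\Pi v$ shows that $R(s)=R(-s)$ and $R'(s)=R'(-s)$. Also $A(s)=A(-s)\in[1/2,2]$.

\paragraph{Consequences of the guarantee.} With probability at least $0.9$, the guarantee for all partitions holds on $X_\lambda$ for infinitely many $\lambda$, and hence for the limiting costs. Fix such a map $\Pi$.

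In (c), the set $v+S_0$ has cost at most $(2\lceil2^z\rceil)^{1/z}/100\le0.06$. Applying the guarantee to the partition into $v+S_0$ and the other $r$ points gives $R'(s)\le0.07$. In all three cases, the guarantee for $\calP(s)$ now gives $1/3\le A'(s)\le3$.

Suppose that $\rho=A'(s)/A'(-s)\ge1$. The partitions $\calP(s)$ and $\calP(-s)$ have the same limiting cost before projection, and $R'(s)\le A'(-s)$. Hence
\[ (1+\eps)^{2z}\ge\frac{A'(s)^z+R'(s)^z}{A'(-s)^z+R'(s)^z}\ge\frac{\rho^z+1}2\ge\rho^{z/2}, \]
and so $\rho\le(1+\eps)^4$. It follows that for every $s$,
\[ 4\langle\Pi_\perp v,\Pi\bar s\rangle=\beta^2\big(A'(s)^2-A'(-s)^2\big)\lesssim\eps,\qquad\text{while}\qquad\|\Pi_\perp v\|=\beta A'(0)\ge1/3 . \]

The vector $\bPi_\perp v$ is independent of the restriction of $\bPi$ to the span of the $S_i$. So $\sqrt t\max_s\langle\bPi_\perp v,\bPi\bar s\rangle/\|\bPi_\perp v\|$ is distributed as $\mathbf G$, and we have shown that $\mathbf G\lesssim\eps\sqrt t$ with probability at least $0.9$. By (G2) and symmetry, $\mathrm{Var}\,\mathbf G\le\max_s\|\bar s\|^2\le\frac\pi2(\Ex\mathbf G)^2$. The Paley--Zygmund inequality then gives $\Pr[\mathbf G\ge\Ex\mathbf G/4]>0.2$. Thus $\Ex\mathbf G\lesssim\eps\sqrt t$. \qed

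\subsection{The Optimal Cost: Proof of Theorem~\ref{thm:lb-opt}}

In this proof $k$ is the number of flats and $j$ is their dimension, so either $k=1$ or $j\le1$. We must show that $t\gtrsim(r+\log k)/\eps^2+z/\eps$.

A $\chi^2_t$ variable has median at most $t$ and variance $2t$, so it lies in $[t-4\sqrt t,t]$ with probability at least $3/8$. Rescaling its density gives, for $0<\eta\le1/2$,
\begin{equation}\label{eq:chi}
\Pr[\chi_t^2\le(1-\eta)t]=(1-\eta)^{t/2}\Ex\big[e^{\eta\chi^2_t/2}\mathbf 1\{\chi_t^2\le t\}\big]\ge\tfrac38\exp\big(-\eta^2t/2-2\eta\sqrt t\big).
\end{equation}

\paragraph{Points and lines.} Take $kr+1$ orthonormal vectors. Every partition has a part with at least $r+1$ points, and any $(k-1)r$ points can be covered by $k-1$ flats. So, both before and after projection, the optimal cost is the least cost of an $(r+1)$-subset. Before projection all these subsets have the same cost.

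Choose $m=\max\{1,\lfloor k/2\rfloor\}$ disjoint subsets of size $r+1$. Their minimizing combinations in Lemma~\ref{lem:formula} are orthogonal vectors $v_1,\dots,v_m$. The map multiplies the optimal cost by at most $\min_i\|\bPi v_i\|/\|v_i\|$, and these $m$ ratios are independent. Since $1-2\eps<(1+\eps)^{-2}$, the probability $p$ in \eqref{eq:chi} for $\eta=2\eps$ must satisfy $(1-p)^m\ge0.9$. Thus $p\le1/(9m)$, and \eqref{eq:chi} gives $\eps^2t\gtrsim\log(2k)$.

\paragraph{One subspace or flat.} Let $j\ge1$. Take a finite symmetric set of unit vectors in $\R^{j+1}$ for which $(\sum_a|\langle x_a,u\rangle|^z)^{1/z}$ varies by a factor of at most $1+\eps$ over unit vectors $u$. A large uniform sample and its negatives will do. By symmetry and convexity, some best hyperplane passes through the origin. The subspace $\Pi(u^\perp)$ costs at most $\|\Pi u\|$ times as much as $u^\perp$. Hence, with probability at least $0.9$,
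\begin{equation}\label{eq:smin}
\|\bPi u\|^2\ge(1+\eps)^{-4}>\theta:=1-4\eps\qquad\text{for all unit }u\in\R^{j+1}.
\end{equation}
Applied to one vector, \eqref{eq:chi} now gives $t\gtrsim1/\eps^2$.

Fix a unit vector $u_0$ and put $\mathbf a=\|\bPi u_0\|^2$. On $u_0^\perp$, the coordinate of $\bPi u$ along $\bPi u_0$ is $\langle\bg,u\rangle/\sqrt t$, where $\bg$ is a standard Gaussian vector in $u_0^\perp$. For $\mathbf u_1=\bg/\|\bg\|$ we have
\[ \langle\bPi u_0,\bPi\mathbf u_1\rangle^2=\mathbf a\|\bg\|^2/t,\qquad\|\bPi\mathbf u_1\|^2=\|\bg\|^2/t+\mathbf b,\qquad t\mathbf b\sim\chi^2_{t-1}. \]
Under \eqref{eq:smin}, the Gram matrix of $\bPi u_0,\bPi\mathbf u_1$ minus $\theta I$ has nonnegative determinant. This says that $\theta\|\bg\|^2/t\le(\mathbf a-\theta)(\mathbf b-\theta)$. With probability at least $1/2$ we have $\|\bg\|^2\gtrsim j$ and $|\mathbf a-1|,|\mathbf b-1|\lesssim1/\sqrt t\lesssim\eps$. Therefore $t\gtrsim j/\eps^2$.

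\paragraph{The dependence on $z$.} In all four problems we now know that $t\gtrsim(r+\log k)/\eps^2$. In particular $t\ge r$, and we may assume $z\ge4$. Take $n$ orthonormal vectors, whose optimal cost is at most $n^{1/z}$. Their images are independent copies of $\bg\sim\mathcal N(0,I_t/t)$. Every $j$-flat lies in a linear subspace of dimension $r$, and the $k$-tuples of such subspaces form a compact set. Letting $n\to\infty$, the guarantee and the uniform law of large numbers yield $r$-dimensional subspaces $L_1,\dots,L_k$ with
\[ \big(\Ex\min_c\dist(\bg,L_c)^z\big)^{1/z}\le1+\eps . \]

Let $\mathbf d=\min_c\dist(\bg/\|\bg\|,L_c)\in[0,1]$, which is independent of $\|\bg\|$. By (G2) and a union bound, the largest squared projection of $\bg$ onto one of the $L_c$ has expectation $O((r+\log k)/t)=O(\eps^2)$. This expectation equals $1-\Ex\mathbf d^2$. So $(\Ex\mathbf d^z)^{1/z}\ge\Ex\mathbf d^2\ge1-O(\eps^2)$, and therefore $(\Ex\|\bg\|^z)^{1/z}\le1+O(\eps)$. On the other hand, for $m=\lfloor z/4\rfloor$,
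\[ (\Ex\|\bg\|^z)^{1/z}\ge(\Ex\|\bg\|^{4m})^{1/(4m)}=\prod_{i=0}^{2m-1}\Big(1+\frac{2i}t\Big)^{1/(4m)}\ge\Big(1+\frac{2m}t\Big)^{1/4}. \]
Hence $t\gtrsim z/\eps$. \qed

\end{document}
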